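\documentclass[12pt]{amsart}
\usepackage[centering,scale=0.75]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\C{\mathbb{C}}
\def\Gm{\mathbb{G}_m}
\def\bfM{\mathbf{M}}
\def\bfN{\mathbf{N}}
\def\bbV{\mathbb{V}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cF{\mathcal{F}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\sA{\mathscr{A}}
\def\sT{\mathsf{T}}
\def\Gr{\mathsf{Gr}}
\def\fc{\mathfrak{c}}
\def\ff{\mathfrak{f}}
\def\fg{\mathfrak{g}}
\def\fk{\mathfrak{k}}
\def\fp{\mathfrak{p}}
\def\fq{\mathfrak{q}}
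\def\ft{\mathfrak{t}}
\def\fz{\mathfrak{z}}
\def\so{\mathfrak{so}}
\def\dG{\check G}
\def\dT{\check T}
\def\dg{\check{\mathfrak g}}
\def\git{/\!\!/}
\def\red{/\!\!/\!\!/}
\def\IC{\operatorname{IC}}
\def\SO{\operatorname{SO}}
\def\Sp{\operatorname{Sp}}
\def\Spin{\operatorname{Spin}}
\def\Sym{\operatorname{Sym}}
\def\Spec{\operatorname{Spec}}
\def\Ext{\operatorname{Ext}}
\def\Hom{\operatorname{Hom}}
\def\Ad{\operatorname{Ad}}

\begin{document}

\title[Orthosymplectic Quivers and Moore--Tachikawa Varieties]{Coulomb Branches of Orthosymplectic Quivers and Moore--Tachikawa Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Coulomb branch of an orthosymplectic quiver on an arbitrary graph, provided that its orthogonal spaces have even dimension. It is a scheme-theoretic Hamiltonian reduction of a product of equivariant Slodowy slices, Moore--Tachikawa varieties and nilpotent cones. For star-shaped quivers this proves the type $D$ mirror conjecture of Benini, Tachikawa and Xie, in every genus and for all good legs. We then show that the minimal nilpotent orbit closures of types $E_6$, $E_7$ and $E_8$ are Coulomb branches of orthosymplectic quivers.
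\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Braverman, Finkelberg and Nakajima attached a Coulomb branch to a complex reductive group $G$ and a symplectic representation of the form $\bfN\oplus\bfN^*$ \cite{BFN18}. For quivers with general linear gauge groups, these varieties have been identified in agreement with three-dimensional mirror symmetry. Dynkin quivers give slices in affine Grassmannians \cite{BFN19a}, cyclic quivers give bow varieties \cite{NT17}, and star-shaped quivers give the Moore--Tachikawa varieties of type $A$ \cite{BFN19b}.

Physics makes parallel predictions for orthosymplectic quivers \cite{GW09,BTX10}. Here the matter usually has no invariant Lagrangian, and we use the Coulomb branch defined by Braverman, Dhillon, Finkelberg, Raskin and Travkin \cite{BDFRT}. Shen, Su and Xiong \cite{SSX26} proposed a quantization of it and, for Dynkin graphs, constructed a homomorphism to it from a shifted twisted Yangian. See \cite{LWW25} for related conjectures. Behind these works lies the question of what the Coulomb branch of an orthosymplectic quiver is. Many of the predicted answers concern unframed quivers on graphs that are not Dynkin diagrams, and have been tested through Hilbert series \cite{CHMZ14,CHS20,BGH20}.

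We answer this question for every graph, when the orthogonal spaces have even dimension. There are three main results.

\subsection*{The Coulomb branch of an orthosymplectic quiver}

For $N\geq2$ put $K_N=\SO_N$ if $N$ is even and $K_N=\Sp_{N-1}$ if $N$ is odd. The Langlands dual of $K_N$ is $\SO_N$. We encode a quiver $Q$ by numbers $N_i$ at its vertices, with opposite parities at adjacent vertices. Put $\dG_i=\SO_{N_i}$, and let $b_i$ be the valency of $i$. To an edge $e$ whose ends carry the numbers $p<q$ we attach
\[
Y_e=\SO_q\times\cS_{(q-p,1^p)},
\]
where $\cS_\rho$ is the Slodowy slice of Jordan type $\rho$. To a gauge vertex $i$ we attach the Moore--Tachikawa variety $X_i$ of $\dG_i$ with $b_i$ punctures. To a framing vertex we attach the nilpotent cone $X_i$ of $\dG_i$. Theorem~\ref{thm:main} states that
\begin{equation}\label{eq:intro}
\cM_C(Q)\cong\Big(\prod_eY_e\times\prod_iX_i\Big)\red\prod_i\dG_i^{\,b_i}.
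\end{equation}
If $Q$ is unframed, one may divide the gauge group by the diagonal $\{\pm1\}$. The formula then holds with $\Spin$ in place of $\SO$.

The right-hand side of \eqref{eq:intro} is the spectrum of the ring of invariants on the scheme-theoretic zero fiber of the moment map. We make no flatness assumption, and we do not normalize or select a component. In particular this scheme is always reduced, irreducible and normal.

\subsection*{Star-shaped quivers}

A partition $\rho$ of $N$ with odd parts determines a linear quiver, the \emph{leg} of $\rho$, starting at $K_N$. These are exactly the legs with even orthogonal spaces whose nodes are all good in the sense of \cite{GW09}. Theorem~\ref{thm:leg} computes the ring object of a leg in the derived Satake category. For the full leg
\[
[K_N]-K_{N-1}-K_{N-2}-\cdots-K_2
\]
it is the regular sheaf. This is the orthosymplectic counterpart of \cite[Theorem 2.11]{BFN19b}.

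Now attach the legs of $\rho^1,\dots,\rho^b$ and $g$ adjoint hypermultiplets to a central vertex $K_N$. Theorem~\ref{thm:star} states that the Coulomb branch is
\[
\mu^{-1}(\cS_{\rho^1}\times\cdots\times\cS_{\rho^b})\subset\cW^{g,b},
\]
where $\cW^{g,b}$ is the Moore--Tachikawa variety of genus $g$ and $\mu$ is its moment map. For $N$ even this is the prediction of Benini, Tachikawa and Xie \cite{BTX10}, in the form given to its type $A$ analogue in \cite{BFN19b}.

\subsection*{Exceptional minimal orbits}

Take $g=0$, two full legs, and a third leg given by
\[
(N,\rho)=(5,(3,1,1)),\qquad(6,(3,1,1,1)),\qquad(8,(5,3)).
\]
Divide the gauge group by $\{\pm1\}$. Theorem~\ref{thm:E} states that the Coulomb branch is the closure of the minimal nilpotent orbit of $E_6$, $E_7$, $E_8$, respectively. These identifications were predicted in the theory of magnetic quivers; see \cite{CHS20,BGH20}.

\subsection*{Earlier work and scope}

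Gluing of ring objects, and its relation to Hamiltonian reduction in the derived category, come from \cite[\S5]{BFN19b}; see also \cite{Nak24,Gin25,DG26}. Our Theorem~\ref{thm:glue} shows that the underived reduction already gives the answer. The recovery of an $S$-dual from a Coulomb branch is due to Ginzburg \cite{Gin25}, following \cite{Tel21,GaW25}. Dias \cite{Dia26} used it to treat an edge and the full leg in type $A$.

The variety $Y_e$ is the dual of an orthosymplectic edge expected in \cite{BZSV}. For $q=p+1$ this is conjectured in \cite{BDFRT}, and the duality in the opposite direction is proved in \cite{BFT22}. A categorical form of the conjecture is stated in \cite{Fu26}. We prove the statement we need in Theorem~\ref{thm:edge}. Finkelberg, Hanany and Nakajima have announced work on orthosymplectic Coulomb branches and bow varieties \cite{FHN}. We have not seen it, and it may overlap with \eqref{eq:intro} for chains and cycles.

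We do not treat orthogonal spaces of odd dimension, for which a single edge is anomalous. All our isomorphisms are isomorphisms of graded algebras. We do not compare Poisson brackets or quantizations.

\subsection*{Organization of the paper}

Section~\ref{sec:ring} proves the gluing theorem. Section~\ref{sec:CB} reviews Coulomb branches of non-cotangent type and shows that they can be recognized in codimension one. Section~\ref{sec:quiver} treats one edge and then an arbitrary quiver. Sections~\ref{sec:star} and~\ref{sec:E} deal with star-shaped quivers and with the exceptional examples.

\section{Ring objects and Hamiltonian reduction}\label{sec:ring}

In this section we recall the derived Satake equivalence and the Moore--Tachikawa varieties. We then prove two results about objects whose costalks satisfy a parity condition.

\subsection{Definition}

Let $G$ be a connected reductive group with maximal torus $T$ and Weyl group $W$. Let $\dG\supset\dT$ be its dual group. A root $\alpha$ of $G$ is a cocharacter of $\dT$, and the coroot $\check\alpha$ is a character of $\dT$. Put $\fc=\ft/W=\dg^*\git\dG$. Let $\Sigma\cong\fc$ be a Kostant slice in $\dg^*$ and $J\to\fc$ the group scheme of regular centralizers. By \cite{DoG02} and \cite[\S2.4]{Ngo10}, for $U$ flat over $\fc$ we have
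\begin{equation}\label{eq:J}
J(U)=\big\{u:U\times_\fc\ft\to\dT\ \big|\ u\text{ is $W$-equivariant, }\check\alpha(u)=1\text{ on each wall }\alpha=0\big\}.
\end{equation}

Let $\cO=\C[[z]]$. We work in the ind-completion of the $G_\cO$-equivariant constructible derived category of the affine Grassmannian $\Gr_G$. We write $j_\lambda:\Gr_\lambda\to\Gr_G$ for the orbits and $\IC_V$ for the perverse sheaf of a $\dG$-module $V$. For an object $\cA$ put
\[
H(\cA)=H^*_{G_\cO}(\Gr_G,\cA),\qquad\Phi(\cA)=\bigoplus_{V\text{ irreducible}}V\otimes\Ext^*(\IC_V,\cA).
\]
We use the following facts from \cite{BF08,BFM05,YZ11}.
\begin{itemize}
\item[(S1)] We have $\Phi(\IC_V)=V\otimes\Sym\dg$, with $\dg$ in degree $2$. The functor $\Phi$ identifies $\Ext^*(\IC_V,\IC_{V'})$ with the space of equivariant homomorphisms of $\Sym\dg$-modules, compatibly with convolution.
\item[(S2)] We have $H_*^{G_\cO}(\Gr_G)=\C[J]$, so the cup product makes $H(\cA)$ a representation of $J$. The representation $H(\IC_V)$ is the restriction of $\Phi(\IC_V)$ to $\Sigma$. Over $\C(\ft)$ we have $J=\dT$, and the weight space of $\lambda$ is the contribution of the fixed point $z^\lambda$.
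\end{itemize}
Thus $\Phi(\cA)$ is a graded $\dG$-equivariant $\Sym\dg$-module. If $\cA$ is a commutative ring object, $\Spec\Phi(\cA)$ is a $\dG$-scheme over $\dg^*$, called the \emph{$S$-dual}. The $!$-pullback along a homomorphism of groups, the pushforward to a direct factor, and $\otimes^!$ all preserve ring objects \cite{BFN19b}.

The regular sheaf $\cR=\bigoplus V^*\otimes\IC_V$ is a ring object with $\Phi(\cR)=\C[T^*\dG]$. It carries a further action of $\dG$ and of $\Sym\dg$. Its costalk at the base point is the coordinate ring of the nilpotent cone $\cN$. Let $\cB$ be the ring object of the $G$-module $\fg\oplus\fg^*$. Following \cite[\S5]{BFN19b}, the \emph{Moore--Tachikawa varieties} \cite{MT12} are
\[
\cW^{g,b}=\Spec H\big(\cR^{\otimes^!b}\otimes^!\cB^{\otimes^!g}\big),\qquad\cW^b=\cW^{0,b}.
\]
They have a Poisson bracket of degree $-2$ and a Hamiltonian action of $\dG^b$, whose moment map comes from the $b$ actions of $\Sym\dg$. One has $\cW^1=\dG\times\Sigma$. One has $\cW^2=T^*\dG$, with one of the two actions twisted by the Chevalley involution. In genus $0$ there is also a construction due to Ginzburg and Kazhdan.

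For affine $\dG$-schemes $Y,Y'$ over $\dg^*$ we put
\[
Y\circ Y'=(Y\times_{\dg^*}Y')\git\dG.
\]
This is the Hamiltonian reduction of $Y\times Y'$, once the bracket on $Y'$ is reversed. Since taking invariants is exact, reduction by a product of groups can be carried out one factor at a time.

Some of our objects have odd degrees on some components of $\Gr_G$. As usual, we remove Koszul signs by twisting products with signs that depend only on the components. The choice does not matter: two commutative domains whose products differ in this way are isomorphic, because a symmetric $2$-cocycle with values in $\C^\times$ is a coboundary.

\subsection{Gluing}

\begin{definition}
An object is \emph{even} if its costalks are finite-dimensional and lie in even degrees. It is a \emph{parity object} if its restriction to each connected component is even up to a shift.
\end{definition}

Each $\IC_V$ is a parity object, and its stalks have the same property. If $\cA$ is a parity object, then $j_\lambda^!\cA$ is a sum of shifted constant sheaves. Hence all connecting maps vanish when we filter $H(\cA)$ or $\Ext^*(\IC_V,\cA)$ by orbits.

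Call a functor $\sT$ to graded vector spaces \emph{exact} if it commutes with shifts and filtered colimits, and takes distinguished triangles of even objects to short exact sequences. Let $\Delta:G_1\to G$ be a homomorphism with finite kernel. Let $\cF$ be a direct sum of parity objects on $\Gr_{G_1}$, and let $\pi$ be the projection of $G_1$ to a direct factor. Then the functors
\begin{equation}\label{eq:T}
\cA\longmapsto H(\cF\otimes^!\Delta^!\cA),\qquad\cA\longmapsto\Phi(\pi_*\Delta^!\cA)
\end{equation}
are exact. Indeed, each is a direct sum of cohomological functors that take even objects to spaces of a single parity.

\begin{theorem}\label{thm:glue}
Let $\sT$ be exact and let $\cA$ be a parity object. There is a natural isomorphism
\[
\big(\Phi(\cA)\otimes_{\Sym\dg}\sT(\cR)\big)^{\dG}\cong\sT(\cA).
\]
If $\cA$ is a ring object and $\sT$ is lax monoidal, it is an isomorphism of algebras.
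\end{theorem}

\begin{proof}
We have
\[
\big(\Phi(\cA)\otimes\sT(\cR)\big)^{\dG}=\bigoplus_V\Ext^*(\IC_V,\cA)\otimes\sT(\IC_V).
\]
By (S1), tensoring over $\Sym\dg$ imposes exactly the relations $\phi\psi\otimes t=\phi\otimes\sT(\psi)t$ for $\psi\in\Ext^*(\IC_{V'},\IC_V)$. So $\phi\otimes t\mapsto\sT(\phi)t$ defines a natural map $\theta_\cA$ from the left-hand side to the right-hand side. It is bijective for $\cA=\IC_V$. In the monoidal case it is multiplicative, by naturality of the monoidal structure.

Both sides commute with filtered colimits. Moreover $\cA$ is the colimit of the objects $i_*i^!\cA$, where $i$ runs over inclusions of closed finite unions of orbits. So we may assume that $\cA$ is constructible and even.

For each $\lambda$, the restriction map
\[
\Ext^*(\IC_\lambda,\cA)\longrightarrow\Ext^*(j_\lambda^*\IC_\lambda,j_\lambda^!\cA)
\]
is surjective by parity. Hence there are a finite sum $\cP_0$ of shifted simple perverse sheaves, with $\cP_0$ even, and a map $\cP_0\to\cA$ that is surjective on every costalk. Its fiber $\cA_1$ is then constructible and even. Choose $\cP_1\to\cA_1$ in the same way. Since $\sT$ and $\Phi$ are exact, we obtain exact sequences
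\[
\sT(\cP_1)\to\sT(\cP_0)\to\sT(\cA)\to0,\qquad\Phi(\cP_1)\to\Phi(\cP_0)\to\Phi(\cA)\to0.
\]
The functor $(-\otimes_{\Sym\dg}\sT(\cR))^{\dG}$ is right exact, and $\theta_{\cP_0}$, $\theta_{\cP_1}$ are bijective. So $\theta_\cA$ is bijective.
\end{proof}

\subsection{The $S$-dual and the Kostant slice}

The next statement is a form of a result of Ginzburg \cite{Gin25}. We include a proof, which follows the method of \cite{Gin91}.

\begin{prop}\label{prop:Kos}
For a parity object $\cA$, the functor $H$ induces an isomorphism
\[
\Phi(\cA)\cong\big(\C[\dG]\otimes H(\cA)\big)^J
\]
of equivariant $\Sym\dg$-modules. It respects products if $\cA$ is a ring object.
\end{prop}

\begin{proof}
Compatibility with the module structures and with products follows from (S2) and the monoidality of $H$. It remains to show that
\[
\Ext^*(\IC_V,\cA)\longrightarrow\Hom_J(H(\IC_V),H(\cA))
\]
is bijective. We may extend scalars to $\C[\ft]$, that is, work $T$-equivariantly. Filter $\cA$ by Iwahori orbits. By parity, $\Ext^*(\IC_V,-)$ and $H$ are exact on this filtration. By the five lemma, it suffices to treat $j_*j^!\cA$, where $j$ is the inclusion of the Iwahori orbit of a point $z^\lambda$.

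In this case $E=H_T^*(j_*j^!\cA)$ is free over $\C[\ft]$ and has weight $\lambda$. The left-hand side is $\Hom_{\C[\ft]}(F_\lambda,E)$, where $F_\lambda$ is the equivariant stalk of $\IC_V$ at $z^\lambda$. The restriction $H_T^*(\IC_V)\to F_\lambda$ is surjective. Indeed, the ordinary stalk is pure, and it is the cohomology of an open neighborhood that contracts to $z^\lambda$. So it is the image of the cohomology of the projective support, and Nakayama's lemma applies. Over $\C(\ft)$, the kernel of the restriction is the sum of the weight spaces other than $\lambda$. Thus the $J$-linear maps from $H_T^*(\IC_V)$ to $E$ are exactly the linear maps that factor through $F_\lambda$.
\end{proof}

\section{Coulomb branches of non-cotangent type}\label{sec:CB}

In this section we collect the properties of the Coulomb branch that we need. We then show that a scheme with a generically simply transitive action of $J$ is determined by its form in codimension one.

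\subsection{Review of \cite{BDFRT}}

Let $\bfM$ be a symplectic representation of $G$ that satisfies the anomaly cancellation condition. The paper \cite{BDFRT} attaches to it a commutative ring object $\cA_{G,\bfM}$. It is obtained from the inner endomorphisms of the module $\C[\bfM_\cO]$ over the Weyl algebra of $\bfM(\!(z)\!)$. The Coulomb branch is
\[
\cM_C(G,\bfM)=\Spec\sA_{G,\bfM},\qquad\sA_{G,\bfM}=H(\cA_{G,\bfM}).
\]
We use the following properties; see also the account in \cite[\S3]{SSX26}.
\begin{itemize}
\item[(B1)] By construction, $\cA_{G,\bfM}$ is compatible with $!$-pullback along homomorphisms of groups, and $\cA_{G,\bfM\oplus\bfM'}=\cA_{G,\bfM}\otimes^!\cA_{G,\bfM'}$. If $\bfM=\bfN\oplus\bfN^*$, it is the ring object of \cite{BFN19b}, up to a shift on each component \cite[Lemma 4.2.1]{BDFRT}.
\item[(B2)] The costalk at $z^\lambda$ is one-dimensional. With the grading of the monopole formula it lies in degree $d(\lambda)=\frac12\sum_\chi|\chi(\lambda)|$, where $\chi$ runs over the weights of $\bfM$ with multiplicity. By anomaly cancellation, the parity of $d$ is constant on components. So $\cA_{G,\bfM}$ is a parity object.
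\item[(B3)] The scheme $\cM_C(G,\bfM)$ is a normal variety of dimension $2\operatorname{rk}G$, flat over $\fc$ \cite[Remark 4.1.4, Lemmas 4.4.1 and 4.5.1]{BDFRT}.
\item[(B4)] Let $L\supset T$ be a Levi subgroup. After extension of scalars to $\C[\ft]$, pushforward gives an algebra homomorphism $\sA_{L,\bfM}\to\sA_{G,\bfM}$, equivariant for the Weyl group of $L$. It becomes bijective once the roots not in $L$ are inverted \cite[Remark 4.1.5, proof of Lemma 4.4.1]{BDFRT}.
\end{itemize}
In particular $\sA_{G,\bfM}\otimes_{\C[\fc]}\C(\ft)=\bigoplus_\lambda\C(\ft)r^\lambda$, where $r^\lambda$ generates the costalk at $z^\lambda$. By \cite[Theorem 4.1]{BFN18}, the product $r^\lambda r^{\lambda'}$ is a nonzero multiple of $r^{\lambda+\lambda'}$, and
\begin{equation}\label{eq:ab}
r^\lambda r^{-\lambda}=\pm\prod_{\chi(\lambda)>0}\chi^{\chi(\lambda)}.
\end{equation}
Hence $J$ acts on $\sA_{G,\bfM}$ by algebra automorphisms, and the Coulomb branch is a $J$-torsor over the generic point of $\fc$.

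For a prime divisor $D\subset\fc$, let $O_D$ be the strict henselization of its local ring.

\begin{lemma}\label{lem:local}
Assume that the weights of $\bfM$ are primitive, have multiplicity one, and are not proportional to roots. If $D$ is the image of a weight hyperplane $\chi=0$, then over $O_D$ there is a $J$-equivariant isomorphism
\[
\cM_C(G,\bfM)\cong\dT\times^{\Gm}\{xy=\chi\}.
\]
Here $\Gm$ is embedded by $\chi$ and acts on $x,y$ with weights $\pm1$. For every other $D$, the Coulomb branch is isomorphic to $J$ over $O_D$.
\end{lemma}

\begin{proof}
Choose a prime $\fp$ of $\C[\ft]$ over $D$, and let $L$ be the Levi subgroup whose roots lie in $\fp$. It has semisimple rank at most one. No weight of $\bfM$ vanishes on the connected center of $L$, so $\bfM=\bfN\oplus\bfN^*$ as an $L$-module. By (B4) and (B1), we may replace $\sA_{G,\bfM}$ by the algebra of \cite{BFN18} for $(L,\bfN)$. By \cite[Lemma 5.11 and Remark 5.14]{BFN18}, we may then discard the summands of $\bfN$ that have no weight in $\fp$. What remains is $(T,\C_{\pm\chi})$ in the first case and $(L,0)$ in the second. Now apply \cite[Theorem 4.1]{BFN18} and (S2).
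\end{proof}

\subsection{Rigidity}

The following argument is modeled on Knop's vanishing theorem for the cohomology of the group scheme $J$ \cite{Kno11}.

\begin{prop}\label{prop:rigid}
Let $C_1,C_2$ be affine schemes with $J$-actions, flat and of finite type over $\fc$. Assume that they are $J$-torsors over the generic point, and that their fibers over points of codimension one are nonempty. If they are equivariantly isomorphic over $O_D$ for every $D$, then they are equivariantly isomorphic. Every equivariant automorphism of $C_1$ is the action of an element of $\dT^W$.
\end{prop}

\begin{proof}
The equivariant isomorphisms over $\C(\ft)$ form a $\dT(\C(\ft))$-torsor $I$ with a compatible action of $W$. Let $\fp$ be a height one prime of $\C[\ft]$ over $D$, with strict henselization $S_\fp$. Choose an isomorphism $\phi_D$ over $O_D$. Every $\phi\in I$ has the form $\phi_Du$ with $u\in\dT(\operatorname{Frac}S_\fp)$. Let $v_\fp(\phi)\in X_*(\dT)$ be the valuation of $u$.

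This does not depend on $\phi_D$. Indeed, the special fiber is nonempty, so the functions regular over $S_\fp$ form a lattice in each weight line. An automorphism over $S_\fp$ preserves these lattices, and so it lies in $\dT(S_\fp)$. This also proves the last assertion, since the units of $\C[\ft]$ are constant.

The valuations are compatible with $W$, and for a given $\phi$ almost all of them vanish. As $\C[\ft]$ is factorial, we can choose $\phi$ so that all of them vanish. Then $w(\phi)=\phi\,c(w)$ with constants $c(w)\in\dT$.

Let $\alpha_i$ be a simple root, with reflection $s_i$. At the prime $(\alpha_i)$ write $\phi=\phi_Du_i$. Since $s_i$ fixes $\phi_D$, we have $c(s_i)=s_i(u_i)u_i^{-1}$. Let $\bar u_i$ be the reduction of $u_i$ modulo $\alpha_i$. Then
\[
c(s_i)=\alpha_i(z_i)^{-1},\qquad z_i=\check\alpha_i(\bar u_i).
\]
The left-hand side is constant, so $z_i\in\C^\times$. Choose $t\in\dT$ with $\check\alpha_i(t)=z_i$ for all $i$, and replace $\phi$ by $\phi t^{-1}$. Now all $z_i$ equal $1$, so $\phi$ is $W$-invariant. By \eqref{eq:J}, each $u_i$ lies in $J(O_D)$.

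Every wall is conjugate to a simple one, and $J$ is \'etale locally $\dT$ away from the walls. So $\phi$ is an isomorphism over every point of codimension one. A flat module over a normal domain is the intersection of its localizations at such points. Hence $\phi$ is an isomorphism over $\fc$.
\end{proof}

\section{Coulomb branches of orthosymplectic quivers}\label{sec:quiver}

In this section we compute the $S$-dual of one edge and deduce \eqref{eq:intro}.

\subsection{Orthosymplectic quivers}

Recall that $K_N$ is $\SO_N$ for $N$ even and $\Sp_{N-1}$ for $N$ odd. Let $\bbV_N$ be its standard representation, which has even dimension.

Let $Q$ be a finite connected graph with at least one edge; multiple edges are allowed. Give each vertex a number $N_i\geq2$, with opposite parities at the two ends of each edge. Declare some univalent vertices to be \emph{framing} vertices and the others to be \emph{gauge} vertices. Put
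\[
G=\Big(\prod_{i\text{ gauge}}K_{N_i}\Big)\Big/Z,\qquad\bfM=\bigoplus_{i-j}\bbV_{N_i}\otimes\bbV_{N_j}.
\]
Here $Z$ is trivial, or, if there is no framing vertex, it may be the diagonal $\{\pm1\}$. We fix $Z$ from now on. The anomaly cancellation condition holds for each edge separately, because the orthogonal spaces have even dimension \cite[\S4.1]{SSX26}. We write $\cM_C(Q)=\cM_C(G,\bfM)$.

Put $G_N=K_N/Z$. Its dual group $\dG_N$ is $\SO_N$ if $Z=1$ and $\Spin_N$ otherwise. We identify $\so_N$ with its dual. For a nilpotent element $f$ of Jordan type $\rho$ in an $\mathfrak{sl}_2$-triple $(e,h,f)$, let $\cS_\rho=f+\ker\operatorname{ad}e$. The symplectic variety $\dG_N\times\cS_\rho$ has moment map $(g,x)\mapsto\Ad(g)x$. It is graded by
\begin{equation}\label{eq:Kaz}
t\cdot(g,x)=\big(g\,t^{-h},\,t^2\Ad(t^h)x\big).
\end{equation}

\subsection{One edge}

Let $2\leq p<q$ with $q-p=2k+1$. Put $G_e=(K_p\times K_q)/Z$, and let $\cA_e$ be the ring object of $\bbV_p\otimes\bbV_q$. The dual group $\dG_e$ is $\SO_p\times\SO_q$ if $Z=1$ and $(\Spin_p\times\Spin_q)/\{\pm1\}$ otherwise. In both cases $\SO_p$ embeds in it diagonally.

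Write $\C^q=\C^p\oplus E$, and take a principal triple in $\so(E)$. Let $\cS=\cS_{(2k+1,1^p)}$ be its Slodowy slice in $\so_q$, and put
\[
Y_{p,q}=\dG_q\times\cS=\dG_e\times^{\SO_p}\cS.
\]
If $\epsilon\in E$ is a highest weight vector, the elements of $\cS$ are
\[
x=A+v\wedge\epsilon+c,\qquad A\in\so_p,\quad v\in\C^p,\quad c\text{ in the Kostant slice of }\so(E).
\]
The moment map of $\dG_e$ is $\mu(g,x)=(-A,\Ad(g)x)$.

\begin{theorem}\label{thm:edge}
There is an isomorphism $\Spec\Phi(\cA_e)\cong Y_{p,q}$ of graded $\dG_e$-schemes over $\so_p\oplus\so_q$.
\end{theorem}

The weights of $\bbV_p\otimes\bbV_q$ are $\pm e_i\pm f_j$, where $e_i$ and $f_j$ are the standard coordinates for $K_p$ and $K_q$. So Lemma~\ref{lem:local} applies to them. We show that $Y_{p,q}$ has the same local form. In this subsection $\fc$, $\Sigma$ and $J$ refer to $G_e$.

\begin{lemma}\label{lem:slice}
The scheme $C=\mu^{-1}(\Sigma)\subset Y_{p,q}$ is flat over $\fc$. Over each $O_D$ it has the form described in Lemma~\ref{lem:local}. Moreover $\C[Y_{p,q}]=(\C[\dG_e]\otimes\C[C])^J$.
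\end{lemma}

\begin{proof}
Put $a(u)=\det(u-A)$ and $b(u)=\det(u-x)$. The vector $\epsilon$ is cyclic for $c$, and $(\epsilon,(u-c)^{-1}\epsilon)$ is a nonzero constant divided by $\det(u-c)$. After rescaling $\epsilon$, a Schur complement therefore gives
\begin{equation}\label{eq:schur}
\frac{b(u)}{a(u)}=\det(u-c)+\big(v,(u-A)^{-1}v\big).
\end{equation}
Suppose that $A$ is diagonal, with eigenvalues $\pm a_i$ such that the $a_i^2$ are distinct and nonzero. Let $v_{\pm i}$ be the corresponding coordinates of $v$. If $p$ is odd there is one more coordinate $v_0$, and the Pfaffian of $x$ is a nonzero multiple of $v_0\prod a_i$. By \eqref{eq:schur}, the image of $x$ in $\fc$ determines $c$ and $v_0$. The remaining coordinates are subject only to
\begin{equation}\label{eq:toric}
v_iv_{-i}=b(a_i)/a'(a_i).
\end{equation}
In particular, the general fiber of $\cS\to\fc$ is a single free $\SO_p$-orbit.

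For a smooth affine Hamiltonian variety, the invariant moment map is equidimensional \cite[Theorem 1.1]{Los09}. So $Y_{p,q}\to\fc$ and $\cS\to\fc$ are flat. They are surjective because they are homogeneous. It follows that $\C[\cS]^{\SO_p}=\C[\fc]$.

Let $\fc^\circ$ be the complement of the images of the weight hyperplanes. Over $\fc^\circ$, the greatest common divisor of $a$ and $b$ has degree at most one. Let $U=\C[A]v\subset\C^p$. Its orthogonal complement in $\C^p$ is stable under $A$, and $x$ acts on it as $A$ does. So this complement has dimension at most one. An element of $\SO_p$ that fixes $x$ is the identity on $U$, which contains a hyperplane, and hence is the identity. By Luna's slice theorem, $Y_{p,q}$ is a $\dG_e$-torsor over $\fc^\circ$. It is therefore smooth over $\fc^\circ$, so $\mu$ takes regular values there, and $C$ is a $J$-torsor over $\fc^\circ$.

Now let $D$ be the image of a weight hyperplane. At its generic point $\mu$ is regular semisimple. Over $O_D$ we may thus describe $C$ by the conditions that $A$ and $\Ad(g)x$ be diagonal. It is a torsor under the maximal torus of $\dG_q$ over the scheme \eqref{eq:toric}. After renumbering, $b(a_1)$ is a uniformizer and the other $b(a_i)$ are units. So $C$ has a unique closed $\dT$-orbit, which lies in the special fiber and is given by $v_1=v_{-1}=0$. On this orbit $x$ and $A$ share the eigenvectors for $\pm a_1$. Hence its stabilizer is the image of the cocharacter $\chi=e_1\pm f_j$ that defines the hyperplane.

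Write $\dT=\chi(\Gm)\times\dT'$, where $\dT'$ is the kernel of the weight of $v_1$. A basis of the characters of $\dT'$ lifts from the closed orbit to semi-invariant functions on $C$. These are invertible, as the closed orbit is unique. Thus $C=\dT'\times C/\dT'$. After rescaling $v_1$ by a unit, $C/\dT'=\{v_1v_{-1}=\chi\}$. This is the form in Lemma~\ref{lem:local}.

Let $Y^{\rm reg}$ be the locus where $\mu$ is regular. By flatness and the two preceding paragraphs, its complement has codimension at least two. The map $\dG_e\times C\to Y^{\rm reg}$ is a $J$-torsor. This gives the flatness of $C$ and the formula for $\C[Y_{p,q}]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:edge}]
By Lemmas~\ref{lem:local} and~\ref{lem:slice} and Proposition~\ref{prop:rigid}, the Coulomb branch $\Spec H(\cA_e)$ is $J$-equivariantly isomorphic to $C$. Proposition~\ref{prop:Kos} and Lemma~\ref{lem:slice} then give $\Phi(\cA_e)\cong\C[Y_{p,q}]$, compatibly with $\dG_e$ and $\mu$.

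The map $\mu$ has degree $2$ for both gradings. By the last assertion of Proposition~\ref{prop:rigid}, the gradings differ by a cocharacter of $\dT^W$. This group is finite unless $p=2$. If $p=2$, consider the semi-invariants for the two standard characters of $\SO_2$. Over $\C[\fc]$ they are generated by $v_1,v_{-1}$ on one side, and by $r^\lambda,r^{-\lambda}$ with $\lambda=(1,0,\dots,0)$ on the other. On each side the two generators have equal degrees. So the cocharacter is trivial.
\end{proof}

\subsection{An arbitrary quiver}

Let $b_i$ be the valency of the vertex $i$, and write $G_i=G_{N_i}$. For an edge $e$ with numbers $p<q$ put $Y_e=Y_{p,q}$. Let $X_i$ be the Moore--Tachikawa variety $\cW^{b_i}$ of $\dG_i$ if $i$ is a gauge vertex, and the nilpotent cone of $\dG_i$ if $i$ is a framing vertex. The group $\prod_i\dG_i^{\,b_i}$ has one factor for each end of each edge. It acts on both $\prod_eY_e$ and $\prod_iX_i$.

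\begin{theorem}\label{thm:main}
There is an isomorphism of graded schemes
\[
\cM_C(Q)\cong\Big(\prod_eY_e\Big)\circ\Big(\prod_iX_i\Big).
\]
\end{theorem}

\begin{proof}
For an edge $e$ joining $i$ and $j$, the Grassmannian of $G_e$ is a union of components of $\Gr_{G_i}\times\Gr_{G_j}$. Extend $\cA_e$ by zero. This does not change the algebra $\Phi(\cA_e)$; it pulls the action back to $\dG_i\times\dG_j$. Let $\cA=\boxtimes_e\cA_e$, a parity object on the Grassmannian of $\prod_iG_i^{b_i}$. By Theorem~\ref{thm:edge}, its $S$-dual is $\prod_eY_e$.

Let $\Delta$ be the diagonal embedding of $\prod_{i\text{ gauge}}G_i$ in this group, trivial on the framing factors. If $Z\neq1$, the support of $\cA_e$ consists of the components on which the coweights at its two ends are both integral or both half-integral. As $Q$ is connected, $\Delta^!\cA$ is supported on $\Gr_G$. By (B1) it equals $\cA_{G,\bfM}$ there, and the same holds if $Z=1$.

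Apply Theorem~\ref{thm:glue} to $\sT=H(\Delta^!-)$. We have $\sT(\cA)=\sA_{G,\bfM}$. The algebra $\sT(\cR)$ is a tensor product over the vertices. A gauge vertex contributes $H(\cR^{\otimes^!b_i})$, and a framing vertex contributes the costalk of $\cR$ at the base point. So $\sT(\cR)=\bigotimes_i\C[X_i]$.
\end{proof}

Together with (B3), this gives the following.

\begin{cor}
The Hamiltonian reduction in Theorem~\ref{thm:main} is reduced, irreducible and normal, of dimension $2\operatorname{rk}G$.
\end{cor}

\section{Star-shaped quivers}\label{sec:star}

In this section we evaluate the reduction along a leg, and we deduce the mirror theorem for star-shaped quivers.

\subsection{Legs}

Let $\rho=(\rho_1\geq\rho_2\geq\cdots)$ be a partition of $N$ with odd parts. Assume that it is not the Jordan type of a regular nilpotent element of $\so_N$. Put $N_j=N-\rho_1-\cdots-\rho_j$, and let $m$ be the last index with $N_m\geq2$. The \emph{leg} of $\rho$ is the chain
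\[
K_{N_0}-K_{N_1}-\cdots-K_{N_m}.
\]
The inequality $\rho_j\geq\rho_{j+1}$ is the condition of \cite{GW09} that the node $K_{N_j}$ be good. Let $\cA_\rho$ be the pushforward of the ring object of this chain to $\Gr_{G_N}$.

We need a case of reduction by stages for Slodowy slices; compare \cite{GJ24}.

\begin{lemma}\label{lem:stages}
Let $\rho'$ be a partition of $p$ with odd parts, all at most $q-p$, and let $\rho=(q-p,\rho')$. Reducing by $\dG_p$, we have
\[
Y_{p,q}\circ(\dG_p\times\cS_{\rho'})\cong\dG_q\times\cS_\rho
\]
as graded $\dG_q$-schemes over $\so_q$.
\end{lemma}

\begin{proof}
The negative of a Slodowy slice is a Slodowy slice for the same orbit. So the left-hand side is $\dG_q\times\cS'$, where
\[
\cS'=\{A+v\wedge\epsilon+c\in\cS\mid A\in\cS_{\rho'}\}.
\]
Let $(e,h,f)$ be the sum of the triples in $\so(E)$ and $\so_p$. It has Jordan type $\rho$. The affine space $\cS'$ contains $f$, and the grading of $\dG_q\times\cS'$ is given by \eqref{eq:Kaz}. The weights on $\cS'$ are positive: on the coordinates of $v$ they are at least $2k+2-(\rho'_1-1)\geq2$.

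The slice $\cS$ is transversal to every adjoint orbit that it meets, and $\cS_{\rho'}$ is transversal to $\SO_p$-orbits in $\so_p$. Hence $\cS'$ is transversal to the orbit of $f$. Since no part of $\rho'$ exceeds $2k+1$, we have
\[
\dim\cS_\rho=\dim\cS_{\rho'}+\sum_j\min(2k+1,\rho'_j)+k=\dim\cS_{\rho'}+p+k=\dim\cS'.
\]

The map $[\so_q,e]\times\cS_\rho\to\so_q$, $(\xi,s)\mapsto\Ad(\exp\xi)s$, is a graded isomorphism of formal neighborhoods at $(0,f)$. So on the formal neighborhood of $f$ in $\cS'$ we can write $x=\Ad(\gamma(x))s(x)$, with graded maps $\gamma$ to $\dG_q$ and $s$ to $\cS_\rho$. Positivity of the weights makes both maps polynomial. By transversality and the dimension count, $s$ is \'etale at $f$. Being graded, it is an isomorphism. The required map is $(g,x)\mapsto(g\gamma(x),s(x))$.
\end{proof}

\begin{theorem}\label{thm:leg}
We have $\Spec\Phi(\cA_\rho)\cong\dG_N\times\cS_\rho$. For $\rho=(1^N)$, the ring object $\cA_\rho$ is isomorphic to the regular sheaf $\cR$.
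\end{theorem}

\begin{proof}
Repeat the proof of Theorem~\ref{thm:main} with the second functor in \eqref{eq:T}. The first vertex now contributes $\Phi(\cR)=\C[T^*\dG_N]$, which is the unit for $\circ$. We obtain
\begin{equation}\label{eq:chain}
\Spec\Phi(\cA_\rho)\cong Y_{N_1,N_0}\circ\cW^2\circ Y_{N_2,N_1}\circ\cdots\circ\cW^2\circ Y_{N_m,N_{m-1}}\circ\cW^1.
\end{equation}
We evaluate this from the right. The partition $(\rho_{m+1},\rho_{m+2},\dots)$ is the regular one for $\so_{N_m}$, so $\cW^1$ is the product of $\dG_{N_m}$ with its Slodowy slice. Composition with $\cW^2$ twists the action by the Chevalley involution, and the moment map accordingly. This does not change $\dG_p\times\cS_{\rho'}$, because a nilpotent orbit with odd parts is stable under the full orthogonal group and under $-1$. The first assertion now follows from Lemma~\ref{lem:stages} by induction.

For $\rho=(1^N)$ we get $\Phi(\cA_\rho)=\C[T^*\dG_N]$. Its degree zero part $\C[\dG_N]$ defines a morphism of ring objects $\cR\to\cA_\rho$. This morphism becomes an isomorphism under $\Phi$. Since the sheaves $\IC_V$ generate the category, it is an isomorphism.
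\end{proof}

\subsection{The mirror theorem}

Let $\rho^1,\dots,\rho^b$ be partitions of $N$ as above, with $b\geq1$. Identify the first vertices of their legs, and let all vertices be gauge vertices. Add $g$ copies of $\fg_N\oplus\fg_N^*$ to the matter,where $\fg_N=\operatorname{Lie}K_N$. Call the resulting theory $Q^g(\rho^1,\dots,\rho^b)$.

\begin{theorem}\label{thm:star}
Let $\mu$ be the moment map of the Moore--Tachikawa variety $\cW^{g,b}$ of $\dG_N$. Then
\[
\cM_C\big(Q^g(\rho^1,\dots,\rho^b)\big)\cong\mu^{-1}(\cS_{\rho^1}\times\cdots\times\cS_{\rho^b}).
\]
In particular, $b$ full legs give $\cW^{g,b}$ itself.
\end{theorem}

\begin{proof}
Repeat the proof of Theorem~\ref{thm:main} with the first functor in \eqref{eq:T}, where $\cF$ is the $!$-pullback of $\cB^{\otimes^!g}$ from the central vertex. That vertex now contributes $\cW^{g,b}$. Reduce along the legs first. By \eqref{eq:chain} and Theorem~\ref{thm:leg}, the $j$-th leg gives $\dG_N\times\cS_{\rho^j}$. Composition with this variety is the passage to the preimage of $\cS_{\rho^j}$.
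\end{proof}

\section{Minimal orbits of type $E$}\label{sec:E}

In this section $Z=\{\pm1\}$, and $X$ is the Coulomb branch of $Q^0((1^N),(1^N),\rho)$ in one of the following cases. The quiver is the chain $K_2-\cdots-K_N-\cdots-K_2$ with a tail attached at $K_N$.
\[
\begin{array}{c|c|c|c|c|c}
N&\rho&\text{tail}&n=\operatorname{rk}G&\fz&\text{type}\\\hline
5&(3,1,1)&\SO_2&11&\so_2&E_6\\
6&(3,1,1,1)&\Sp_2-\SO_2&17&\so_3&E_7\\
8&(5,3)&\Sp_2&29&0&E_8
\end{array}
\]
Here $\fz$ is the centralizer in $\so_N$ of an $\mathfrak{sl}_2$-triple of type $\rho$.

\begin{theorem}\label{thm:E}
The Coulomb branch $X$ is isomorphic to the closure of the minimal nilpotent orbit of the indicated type, with linear functions in degree $2$.
\end{theorem}

Write $\sA=\C[X]$. By (B3), $X$ is a normal variety of dimension $2n$. By Theorem~\ref{thm:star}, it is the preimage of $\cS_\rho$ under the third moment map of $\cW^3$. This is a Whittaker reduction. So $X$ has a Poisson bracket of degree $-2$, and the degree $2$ part $\ff$ of $\sA$ is a Lie algebra. The group $\Spin_N\times\Spin_N$ and the centralizer of the triple act on $X$. Their moment maps give a subalgebra
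\[
\fk\oplus\fz\subset\ff,\qquad\fk=\so_N\oplus\so_N.
\]
We will show that $\ff$ is the exceptional Lie algebra. Let $V=\C^N$.

\subsection{Functions of degree two}

\begin{lemma}\label{lem:deg2}
We have $\ff=\ff_0\oplus\ff_1$, a $\mathbb Z/2$-grading, with $\ff_0=\fk\oplus\fz\oplus(V\otimes V)$. The $\fk$-module $\ff_1$ is a sum of tensor products of two spin modules, and $\dim\ff_1=32,64,128$, respectively. The algebra $\fz$ acts trivially on $V\otimes V$. For $N=5$ it acts on $\ff_1$ with two opposite nonzero weights. For $N=6$ it acts on $\ff_1$ by copies of its two-dimensional module.
\end{lemma}

\begin{proof}
Let $\cA'$ be the ring object of the leg of $\rho$, on the Grassmannian of its group $G'=(K_N\times\text{tail})/Z$. By Theorem~\ref{thm:leg},
\begin{equation}\label{eq:RR}
\sA=H(\cR\otimes^!\cR\otimes^!\cA'),
\end{equation}
where $\cR$ is pulled back from $\Gr_{G_N}$. Filter this by orbits. They are indexed by a dominant coweight $\lambda$ of $G_N$, a coweight $m\geq0$ of $\Sp_2$ if $N=6,8$, and a coweight $l$ of $\SO_2$ if $N=5,6$. The coordinates are all integers or all half-integers.

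The costalk of $\cR$ at $z^\lambda$ begins in degree $\dim\Gr_\lambda$ with $V_\lambda^*$. Passing from a costalk to the cohomology of an orbit lowers degrees by twice its dimension. So by (B2) the graded piece begins with $V_\lambda^*\otimes V_\lambda^*$ in degree
\[
\begin{cases}
2\sum_{i=1}^2\max(|\lambda_i|,|l|),&N=5,\\
2\sum_{i=1}^3\max(|\lambda_i|,m)+2\max(m,|l|)-4m,&N=6,\\
2\sum_{i=1}^4\max(|\lambda_i|,m)-4m,&N=8.
\end{cases}
\]
This degree is at least $2$ for every nonzero coweight. It equals $2$ exactly in the following cases:
\begin{itemize}
\item $\lambda=(1,0,\dots,0)$ and the other coordinates vanish;
\item all coordinates are $\pm\frac12$;
\item $N=6$, $\lambda=0$, $m=0$ and $l=\pm1$.
\end{itemize}
The zero orbit contributes $\C[\cN]^{\otimes2}\otimes H^*_{G'}(\mathrm{pt})$. Its degree $2$ part is $\fk$, together with one invariant if $N=5,6$. So the $\fk$-invariants in $\ff$ have dimension $1,3,0$, and they form $\fz$. The half-integral coweights contribute $\ff_1$, of dimension $2\cdot16$, $4\cdot16$, $2\cdot64$.

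The element $-1\in\Spin_N$ acts in the same way through the three factors, namely by the sign of the component. This defines the $\mathbb Z/2$-grading. For $N=5,6$ this element lies in the subgroup $\Spin_{N-3}$ with Lie algebra $\fz$. The $\fk$-multiplicity spaces have dimension $1$ for $V\otimes V$ and $2$ in $\ff_1$. This proves the claims about $\fz$ for $N=6$. For $N=5$ we also use that the centralizer of the triple has an element acting on $\fz$ by $-1$, so that the weights are symmetric.
\end{proof}

\begin{lemma}\label{lem:so2N}
We have $\ff_0\cong\so_{2N}\oplus\fz$, and $\ff_1$ is a sum of half-spin modules of $\so_{2N}$.
\end{lemma}

\begin{proof}
View $V\otimes V\subset\ff$ as a matrix $x$ of functions on $X$. Suppose that its entries Poisson commute. The matrix $xx^t$ is invariant under the second $\Spin_N$. By \eqref{eq:RR}, the algebra of such invariants is $\C[\so_N]\otimes_{\C[\so_N]^{\SO_N}}\C[\cS_\rho]$. In degree $4$ it contains the traceless symmetric matrices only once, as the traceless part of $A^2$, where $A$ is the first moment map. So the traceless part of $xx^t$ is a constant multiple of that of $A^2$. The entries of the latter do not Poisson commute, since they define a generically finite map on a regular semisimple orbit. Hence $xx^t$ is a scalar matrix.

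Now localize \eqref{eq:RR} to the torus fixed points. By (S2), the fixed point $z^\lambda$ contributes to $H(\cR)$ the functions on $\Spin_N$ of right weight $\lambda$. Let $\epsilon_\lambda$ be a weight basis of $V$. Then
\[
x=\sum_\lambda u_\lambda\;g_1\epsilon_\lambda\otimes g_2\epsilon_\lambda,
\]
where $g_1,g_2\in\Spin_N$, and $u_\lambda$ lies in the localized Coulomb branch algebra of $\cA'$. The eigenvalues of $xx^t$ are the products $u_\lambda u_{-\lambda}$.

Let $a_i$ be the coordinates on the Cartan subalgebra of $K_N$, and $\pm y$ the weights of the two-dimensional space at the first vertex of the tail. By the proof of Lemma~\ref{lem:deg2}, $x$ is supported on the closure of the orbit of $(1,0,\dots,0)$, and it is the lowest class on that orbit. So for a nonzero weight $\lambda$ of $V$, the element $u_\lambda$ is $r^\lambda$ times a nonzero rational function of $a$ alone. By \eqref{eq:ab}, the eigenvalues of $xx^t$ include
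\[
\phi_1(a)(y^2-a_1^2)\quad\text{and}\quad\phi_2(a)(y^2-a_2^2),\qquad\phi_1,\phi_2\neq0.
\]
These are different, a contradiction.

The module $\Lambda^2(V\otimes V)$ contains neither $V\otimes V$ nor the trivial module. So $\fk\oplus(V\otimes V)$ is a symmetric Lie algebra, and we have shown that it has no nonzero abelian ideal. By Cartan's classification of symmetric pairs it is $\so_{2N}$. A coordinate cocharacter of $\fk$ acts on $\ff_1$ with weights $\pm\frac12$. The only irreducible $\so_{2N}$-modules with this property are the half-spin modules.
\end{proof}

\subsection{The exceptional Lie algebra}

By Lemmas~\ref{lem:deg2} and~\ref{lem:so2N}, the $\ff_0$-module $\ff_1$ is a sum of two half-spin modules with opposite $\fz$-weights if $N=5$. It is the tensor product of a half-spin module and $\C^2$ if $N=6$, and a half-spin module if $N=8$. In each irreducible summand, the orbit of a highest weight vector has dimension $11$, $17$, $29$, respectively, which is $n$.

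\begin{lemma}\label{lem:nonab}
The subspace $\ff_1$ is not abelian.
\end{lemma}

\begin{proof}
Suppose that it is. The action of $\ff$ integrates to a group $F=F_0\ltimes\ff_1$, which commutes with the grading. Let $(\eta,\psi)\in\ff_0^*\oplus\ff_1^*$ be the image of a general point of $X$. Then $\psi$ has a nonzero component in each irreducible summand. Let $\fq'$ be its stabilizer in $\ff_0$. The group $\ff_1$ translates $\eta$ by the whole of $\fq'^\perp$. So
\begin{equation}\label{eq:dim}
2n=\dim X\geq\dim F(\eta,\psi)\geq2\dim F_0\psi\geq2n.
\end{equation}
For the last inequality, note that an orbit in the projectivization of an irreducible module has at least the dimension of the closed orbit, with equality only for that orbit. Thus equality holds throughout \eqref{eq:dim}, and $F$ has an open orbit in $X$. This orbit is stable under the grading. So $F_0\psi$ is a cone of dimension $n$, and it projects onto the highest weight orbit of each summand.

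Let $N=5$. The orbit $F_0\psi$ is stable under scaling the two summands by $(t,t)$ and by $(t,t^{-1})$. Its dimension is then at least $n+1$, a contradiction.

Let $N=6$ or $8$. Then $\psi$ is a highest weight vector, and $\fq'$ has codimension one in a parabolic subalgebra $\fq$. By equality in \eqref{eq:dim}, the restriction $\eta|_{\fq'}$ takes finitely many values on the points of the open orbit over $\psi$. Combining the grading with the action of $F_0$, we can rescale it while keeping $\psi$ fixed. So it vanishes.

Therefore $\eta|_\fq$ is a multiple $s$ of the highest weight. This defines a nonzero $F_0$-invariant function $s$ of degree $2$ on the open orbit. Its square is a multiple of $(\eta,\eta)$, for an invariant form on $\ff_0$. Since $X$ is normal, $s$ is regular, so $s\in\ff$. But $\ff$ has no $\ff_0$-invariants in these two cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
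If $\ff$ is not semisimple, it has a nonzero abelian ideal $\mathfrak a=\mathfrak a_0\oplus\mathfrak a_1$ that respects the $\mathbb Z/2$-grading. If $\mathfrak a_0\neq0$, then $N=5$ and $\mathfrak a_0=\fz$. This forces $\mathfrak a_1=\ff_1$, contrary to Lemma~\ref{lem:nonab}. So $\mathfrak a_0=0$ and $[\mathfrak a_1,\ff_1]=0$. Then either $\mathfrak a_1=\ff_1$, or $N=5$ and $\mathfrak a_1$ is one of the two summands. In the latter case the other summand is abelian, because of its $\fz$-weight. In both cases $\ff_1$ is abelian, which is again impossible.

So $(\ff,\ff_0)$ is a semisimple symmetric pair with isotropy representation $\ff_1$. By Cartan's classification it is
\[
(\mathfrak e_6,\so_{10}\oplus\so_2),\qquad(\mathfrak e_7,\so_{12}\oplus\mathfrak{sl}_2),\qquad(\mathfrak e_8,\so_{16}).
\]

We conclude by an argument in the spirit of \cite{BK94}. The simply connected group of $\ff$ acts on $X$, with a nonzero moment map $X\to\ff^*$. The minimal nilpotent orbit $O_{\min}$ has dimension $2n=\dim X$, and every other nonzero coadjoint orbit has larger dimension. Hence $X$ has an open orbit that covers $O_{\min}$. In type $E$ the orbit $O_{\min}$ is simply connected, so
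\[
\C[\overline{O}_{\min}]\subset\sA\subset\C[O_{\min}].
\]
The two outer algebras are equal, because $\overline O_{\min}$ is normal.
\end{proof}

\end{document}
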